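# The Kondo Hamiltonian in Fock space: self-adjointness without cut off, and screening

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a spin coupled to a fermion field through a point interaction that is quadratic in the creation and annihilation operators: the Kondo model, with any spin and any number of channels. If the ultraviolet cut off is removed while the coupling tends to zero at the right logarithmic rate, the Hamiltonian minus its ground state energy converges in norm resolvent sense. The limit is an interacting self-adjoint operator on the original Fock space. It does not depend on the shape of the cut off, and it contains a single energy scale. We then prove the Kondo effect: for spin 1/2, the zero temperature magnetization of the impurity vanishes with the magnetic field. This holds for the limit operator. It also holds at all small antiferromagnetic couplings in any metal whose density of states is positive and Lipschitz near the Fermi level.

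## 1. Introduction

Let $\mathscr H_1=\mathbb C^{2s+1}$, with spin matrices $S^1,S^2,S^3$, and let $\mathscr H_2=L^2(\mathbb R;\mathbb C^2\otimes\mathbb C^k)$. On
$$\mathscr H=\mathscr H_1\otimes\Gamma_a(\mathscr H_2),$$
where $\Gamma_a$ denotes the antisymmetric Fock space, we consider
$$H_{\Lambda,J}=H_0+JV_\Lambda,\qquad V_\Lambda=\tfrac12\sum_{\mu=1}^3S^\mu\,\psi^*(\chi_\Lambda)\,\sigma^\mu\,\psi(\chi_\Lambda).\tag{1}$$
Here $H_0$ is the energy of a free Fermi gas with $k$ channels, $\psi$ is its field, and $\sigma^\mu$ are the Pauli matrices. The form factor is $\chi_\Lambda(p)=\chi(p/\Lambda)$, with $\chi(0)=1$. This is the Kondo model [8]. We take $J>0$ and ask two questions. Does (1) define a self-adjoint operator when $\Lambda\to\infty$? What becomes of the spin at the bottom of the spectrum?

Falconi [1] proved essential self-adjointness for operators on such tensor products whose interaction is at most quadratic and has regular form factors. He proposed more singular systems as the next goal. Most known constructions without cut off are of two kinds. Either the interaction is subcritical, as in Nelson's model [2] and its extensions [3], or it is critical but conserves the number of particles, as for point interactions in the plane [4]. Supercritical spin-boson couplings are studied in [5]. For the Pauli–Fierz operator, the main example of [1], mass renormalization breaks down [6].

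The operator (1) is critical, it creates pairs from the vacuum, and its coupling must be renormalized at every order of perturbation theory. Models of this kind have been constructed in the Euclidean formalism [7]. We know of no construction as an operator in Fock space.

Physicists understand (1) through scaling arguments [9], Wilson's numerical renormalization group [10], the Bethe ansatz [11] and current algebra [12]; see [13] for general $s$ and $k$. These methods predict a universal limit governed by one scale. They also predict that a spin 1/2 is completely screened, however small $J>0$ is.

The closest rigorous results known to us are the following. Mattis [14] proved that the ground state of a finite system is a singlet. Benfatto, Gallavotti and Jauslin [15] established the Kondo effect in a hierarchical model. There are also theorems on the $1/r^2$ Ising chain [16] and on the spin-boson model [17], which are related to (1) by formal bosonization. To our knowledge, neither prediction had been proved for (1) itself. We prove the first in Theorem 3.1 and the second in Theorem 4.1.

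The first proof iterates Schur complements, following Anderson [9] and Bach, Fröhlich and Sigal [18]. We carry out the iteration in a Banach algebra of time-ordered words, where the boundedness of Fermi fields removes all combinatorial difficulties.

The second proof shows that the total spin of the impurity and its cloud is quantized, and that it is strictly smaller than $s$. It uses the current algebra of [12] and an exact form of the first order Knight shift known in physics [19]. The dichotomy is reminiscent of the Thouless effect [16].

### 1.1. Paper organization

Section 1.2 fixes the notation and Section 2 states the assumptions. Section 3 removes the cut off, and Section 4 proves screening. Section 5 gives applications. Section 6 lists what remains open.

### 1.2. Definitions and notations

- The operators $a_\alpha^\#(\varphi)$, $\alpha=1,\dots,2k$, create and annihilate particles, and $\Omega$ is the vacuum. Negative momenta describe holes. For real $\varphi\in L^2(\mathbb R)$, the vector $\psi(\varphi)$ has components
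$$\psi_\alpha(\varphi)=a_\alpha(1_{p>0}\varphi)+a_\alpha^*(1_{p<0}\varphi).$$
These operators are bounded by $\|\varphi\|$.

- Let $\mathcal O$ be a polynomial in the $a^\#$ with coefficients in $\operatorname{End}\mathscr H_1$, and let $\langle\mathcal O\rangle_\Omega\in\operatorname{End}\mathscr H_1$ be its vacuum expectation. Uniformly in $\|\Psi\|\le1$,
$$\langle\Psi,(\mathcal O-\langle\mathcal O\rangle_\Omega)\Psi\rangle\to0\quad\text{as }\langle\Psi,H_0\Psi\rangle\to0.\tag{2}$$
This follows from normal ordering and the bound $\|a(\varphi)\Psi\|\le\|1_{|p|<\delta}\varphi\|+\delta^{-1/2}\|\varphi\|\,\|H_0^{1/2}\Psi\|$.

- The *residual moment* of a semi-bounded operator $H$ is
$$\mathcal M(H)=\lim_{B\downarrow0}\frac{\inf\operatorname{spec}H-\inf\operatorname{spec}(H-BS^3)}{B}.\tag{3}$$
The limit exists by concavity. It is the magnetization at zero temperature in a vanishing field, and $\mathcal M(H_0)=s$.

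- Let $P$ be an orthogonal projection and $\bar P=1-P$. Let $\mathsf H$ be a bounded perturbation of a self-adjoint operator commuting with $P$. Suppose that $\bar{\mathsf H}=\bar P\mathsf H\bar P$ is invertible on $\operatorname{ran}\bar P$. The *Schur complement* is $\mathsf H_P=P\mathsf HP-P\mathsf H\bar{\mathsf H}^{-1}\mathsf HP$. If it is invertible, then so is $\mathsf H$, and
$$\mathsf H^{-1}=\bar{\mathsf H}^{-1}+(P-\bar{\mathsf H}^{-1}\mathsf HP)\,\mathsf H_P^{-1}\,(P-P\mathsf H\bar{\mathsf H}^{-1}).\tag{4}$$

## 2. Assumptions on $H$

**Assumption A$_0$.** We have $s\in\{\frac12,1,\frac32,\dots\}$, $k\ge1$ and $H_0=1\otimes d\Gamma(|p|)$.

The linear dispersion is not a restriction, since the band structure can be put into $\chi$ (Section 5.1). We use two different assumptions on the interaction.

**Assumption A$_I$.** The function $\chi\in L^2(\mathbb R)$ is real, even, and equal to 1 on some interval $[-\delta,\delta]$.

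In this case we define $c_\chi>0$ by
$$\log c_\chi=\lim_{r\downarrow0}\Big(\log r+\int_r^\infty\chi(p)^2\,\frac{dp}p\Big).$$

**Assumption A$_I'$.** The function $\chi\in L^2(\mathbb R)$ is real, belongs to the Sobolev space $H^1$ on a neighbourhood of $0$, and satisfies $\chi(0)=1$.

Under either assumption $V_\Lambda$ is bounded, so $H_{\Lambda,J}$ is self-adjoint on $D(H_0)$. Since $\langle V_\Lambda\rangle_\Omega=0$, the bottom of its spectrum is at most $0$. A dilation of momenta maps $H_{\Lambda,J}$ to $\Lambda H_{1,J}$.

Under A$_I$ it is convenient to use real fields. Identify $\mathscr H_2$ with $L^2(\mathbb R_+;\mathbb C^{4k})$ so that, on even real functions,
$$\psi_\alpha=(\gamma_\alpha+i\gamma_{\alpha+2k})/\sqrt2,\qquad\gamma_a(\varphi)=a_a^*(\varphi)+a_a(\varphi).$$
Let $\mathsf e^\mu$ be the real $4k\times4k$ matrix of $-i\sigma^\mu\otimes1$. These matrices are antisymmetric and multiply like the quaternion units. Then
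$$V_\Lambda=\sum_{a,b}G_{ab}\,\gamma_a(\chi_\Lambda)\gamma_b(\chi_\Lambda),\qquad G=\frac i4\sum_\mu S^\mu\otimes\mathsf e^\mu,\qquad G^2=\frac{s(s+1)}{16}-\frac14G.\tag{5}$$

We call a family $(N_{a_1\dots a_m})$ in $\operatorname{End}\mathscr H_1$ *invariant* if it is fixed by each of the following:

- joint spin rotations of $\mathscr H_1$ and of the indices;
- the group $Sp(k)$ of orthogonal matrices commuting with the $\mathsf e^\mu$, acting on the indices;
- conjugation by the antiunitary time reversal of $\mathscr H_1$, which sends $S^\mu$ to $-S^\mu$.

For $m=0$, the invariant matrices are the real multiples of the identity. For $m=2$, the invariant families are $xG_{ab}+y\delta_{ab}$ with $x,y$ real. Indeed, the commutant of $Sp(k)$ is spanned by $1$ and the $\mathsf e^\mu$, and every vector operator on $\mathscr H_1$ is a multiple of $S$.

## 3. Direct proof of self-adjointness

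**Theorem 3.1.** *Assume A$_0$. There are a real number $\beta$ and densely defined self-adjoint operators $H_T^{\rm ren}\ge0$ on $\mathscr H$, $T>0$, that depend only on $s$ and $k$ and have the following property. Let $\chi$ satisfy A$_I$, let $J_n>0$ tend to $0$, and suppose that*
$$T_n:=c_\chi\,\Lambda_n\,J_n^{\beta}\,e^{-1/J_n}\longrightarrow T\in(0,\infty).$$
*Put $H_n=H_{\Lambda_n,J_n}$ and $E_n=\inf\operatorname{spec}H_n$. Then $H_n-E_n\to H_T^{\rm ren}$ in norm resolvent sense. Moreover, a dilation maps $H_T^{\rm ren}$ to $TH_1^{\rm ren}$.*

*Proof.* We prove convergence allowing $\chi$ to vary with $n$ in a finite set. Interlacing two sequences then shows that the limit depends only on $T$. The last assertion follows by dilating the sequence. Constants are independent of $n$, which is taken large.

**Step 1. Words.** A *word* is a sequence $w=(t_0,x_1,t_1,\dots,x_m,t_m)$, where $t_i\ge0$ and each letter $x_i$ is one of the symbols $\gamma_a,\dot\gamma_a$. Its length is $m$ and its duration is $t=\sum t_i$. Words are multiplied by concatenation, adding the two times that meet.

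Let $\mathfrak A_r$ be the space of $\operatorname{End}\mathscr H_1$-valued measures on words of even length that are invariant in the indices $a$ and satisfy
$$\|W\|_r=\int2^me^{rt}\,d|W|(w)<\infty.$$
It is a real Banach algebra under convolution.

Let $\mathscr F=\Gamma_a(L^2((0,1);\mathbb C^{4k}))$. For $z\ge-r$ put $h=d\Gamma(p)+z$. Represent the letters by $\gamma_a=\gamma_a(1_{(0,1)})$ and $\dot\gamma_a=[h,\gamma_a]$, which have norm at most 1. On $\mathscr H_1\otimes\mathscr F$ define
$$W(z)=\int dW(w)\otimes e^{-t_0h}x_1e^{-t_1h}\cdots x_me^{-t_mh},\qquad\mathsf H_W(z)=h+W(z).\tag{6}$$
The map $W\mapsto W(z)$ is a homomorphism of norm at most 1. We write $\tau_c$ for the multiplication of each word by $e^{-ct}$, so that $(\tau_cW)(z)=W(z+c)$. The map $(c,W)\mapsto\tau_cW$ is analytic from $\mathfrak A_r$ to $\mathfrak A_{r'}$ for $r'<r$ and $c$ small.

Let $V=\sum G_{ab}\gamma_a\gamma_b$, with all times equal to zero. Call a word *irrelevant* if its length is at least four, or if it has length two and contains a dotted letter. Let $\mathfrak I\subset\mathfrak A_{1/4}$ consist of the elements carried by irrelevant words. Let $\mathfrak I_2\subset\mathfrak I$ consist of those of length two. We now construct a map on small elements $W=JV+K$, with $J\in\mathbb R$ and $K\in\mathfrak I$.

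**Step 2. Elimination of a shell.** Fix $L=32$. A dilation identifies $\mathscr F$ with $\mathscr F^{\rm s}\otimes\mathscr F$, where $\mathscr F^{\rm s}$ is the Fock space over the shell $1<p<L$. Let $H^{\rm s}$ be the energy of the shell and $\Pi$ its fermion parity. Under the dilation,
$$d\Gamma(p)\to\frac{H^{\rm s}+d\Gamma(p)}L,\qquad\gamma_a\to\frac{\gamma_a^{\rm s}+\Pi\gamma_a}{L^{1/2}},\qquad\dot\gamma_a\to\frac{\dot\gamma_a^{\rm s}+\Pi\dot\gamma_a}{L^{3/2}}.\tag{7}$$
Thus $L\,\mathsf H_W(z/L)$ becomes $H^{\rm s}+h+\hat W(z)$.

Expand the sums in (7). Each word of $W$ gives $2^m$ terms. Each term is $L$ times a shell operator times a word of duration $t/L$, made of the surviving letters. Including its power of $L$, a shell letter has norm at most 1. A surviving letter has weight $2L^{-1/2}\le1$, or $2L^{-3/2}$ if it is dotted. Hence the total mass of $\hat W$, weighted as in $\|\cdot\|_{1/2}$, is at most $L\|W\|_{1/4}$.

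Let $P$ project onto the vacuum of the shell. The operator
$$\bar R=\bar P(H^{\rm s}+h)^{-1}=\int_0^\infty\bar Pe^{-tH^{\rm s}}\otimes e^{-th}\,dt$$
has weighted mass at most $\int_0^\infty e^{-t}e^{t/2}dt=2$. Taking expectations in the shell vacuum, put
$$W_{\rm I}=\sum_{l\ge0}(-1)^l\big\langle\hat W(\bar R\hat W)^l\big\rangle^{\rm s}.\tag{8}$$
These expectations are real, continuous in the times and $O(4k)$-invariant. They vanish for an odd number of shell letters. So (8) is a convergent power series in $W$ with values in $\mathfrak A_{1/2}$. For $z\ge-\frac12$, the Schur complement of $L\,\mathsf H_W(z/L)$ is $\mathsf H_{W_{\rm I}}(z)$.

**Step 3. Normal form.** The part of $W_{\rm I}$ of length zero is a real scalar measure $\nu$ on $[0,\infty)$. Let $\xi$ be the small solution of $\xi+\int e^{-t\xi}d\nu(t)=0$, given by the implicit function theorem. Then
$$h+\xi+\int e^{-t(h+\xi)}d\nu(t)=(1-X_{\rm I})h,\qquad X_{\rm I}=\int d\nu(t)\,e^{-t\xi}\int_0^te^{-t'h}dt'.$$
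It follows that $\mathsf H_{W_{\rm I}}(z+\xi)=(1-X_{\rm I}(z))\,\mathsf H_{W_{\rm II}}(z)$, where
$$W_{\rm II}=(1-X_{\rm I})^{-1}\tau_\xi(W_{\rm I}-\nu)\in\mathfrak A_{3/8}$$
has no part of length zero.

Next consider an undotted word of length two and duration $t$. Commuting the exponentials to the right gives
$$e^{-t_0h}\gamma_ae^{-t_1h}\gamma_be^{-t_2h}=\gamma_a\gamma_b-\gamma_a\gamma_b\Big(\int_0^te^{-t'h}dt'\Big)h+Y,\tag{9}$$
where
$$Y=-\int_0^{t_0}e^{-t'h}\dot\gamma_ae^{-(t_0+t_1-t')h}\gamma_be^{-t_2h}dt'-\int_0^{t_0+t_1}\gamma_ae^{-t'h}\dot\gamma_be^{-(t-t')h}dt'.$$
The term $Y$ consists of irrelevant words of duration $t$, and its total variation is at most $2t$.

Integrating (9) against $W_{\rm II}$ yields $W_{\rm II}(z)=\tilde V-X_{\rm II}(z)h+K_{\rm II}(z)$. Here $X_{\rm II}$ has length two, $K_{\rm II}$ is irrelevant, and both lie in $\mathfrak A_{5/16}$. By invariance, $\tilde V=J'V+y\sum_a\gamma_a\gamma_a$ with $J',y\in\mathbb R$. Therefore
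$$\mathsf H_{W_{\rm II}}=(1-X_{\rm II})(h+\tilde V+\tilde K),\qquad\tilde K=(1-X_{\rm II})^{-1}(K_{\rm II}+X_{\rm II}\tilde V),$$
and $\tilde K$ is irrelevant.

As operators, $\gamma_a^2=1$, so the term with $y$ equals the constant $4ky$. Put
$$K'=\tau_{-4ky}\tilde K,\qquad\varepsilon=\xi-4ky,\qquad1-X=\tau_{-4ky}\big[(1-X_{\rm I})(1-X_{\rm II})\big].$$
With $W'=J'V+K'$ we obtain, for $z\ge-\frac14$,
$$\mathsf H_{W_{\rm I}}(z+\varepsilon)=(1-X(z))\,\mathsf H_{W'}(z).\tag{10}$$
All of $J'$, $K'\in\mathfrak I$, $\varepsilon$ and $X\in\mathfrak A_{1/4}$ are analytic functions of $(J,K)$ near $0$.

**Step 4. Terms of low order.** We have $\langle\hat V\rangle^{\rm s}=V$. So at first order in $J$ we get $J'=J$, while $K'$, $\varepsilon$ and $X$ vanish.

At first order in $K$, write $J'=\lambda(K)$ and $K'=AK$. Consider one of the $2^m$ terms coming from a word of $K$ of duration $t$.

- If the surviving word is irrelevant, it contributes weight at most $(16/L)e^{t/4}$ to $K'$.
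- If it is an undotted pair, it contributes through $Y$ at most $4\cdot(2t/L)e^{t/4L}\le(16/L)e^{t/4}$.
- If it has length zero, it does not contribute.

Hence $\|A\|\le\frac12$. A word of length two with a dot cannot produce an undotted pair. Hence $A\mathfrak I_2\subset\mathfrak I_2$, and $\lambda$ vanishes on $\mathfrak I_2$.

The term of order $J^2$ in (8) is $-J^2\langle\hat V\bar R\hat V\rangle^{\rm s}$. Each factor $\hat V$ must contain a shell letter, so only words of length zero or two survive. With $f=1_{(1,L)}$, the part of length two is
$$-4J^2\sum_{a,b}(G^2)_{ab}\int_0^\infty dt\int f(p)^2e^{-tp}dp\ \ \gamma_ae^{-th}\gamma_b.$$
By (5) and (9), it contributes $J^2\int f^2dp/p$ to $J'$, and an element of $\mathfrak I_2$ to $K'$. Put $b=\log L$. Up to errors $O(|J|^3+|J|\|K\|+\|K\|^2)$,
$$J'=J+\lambda(K)+bJ^2,\qquad K'=AK+J^2K_*,\qquad K_*\in\mathfrak I_2.\tag{11}$$
Moreover, $|\varepsilon|+\|X\|\le C(J^2+\|K\|)$.

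Introduce the coordinate $g=J+\lambda((1-A)^{-1}K)$. Since $\lambda((1-A)^{-1}K_*)=0$, there are a number $c$ and a bounded functional $\lambda_1$ such that
$$\begin{aligned}g'&=g+bg^2+cg^3+g\,\lambda_1(K)+O(g^4+g^2\|K\|+\|K\|^2),\\K'&=AK+g^2K_*+O(|g|^3+|g|\|K\|+\|K\|^2).\end{aligned}\tag{12}$$

Steps 2 and 3 also apply once to $H_{\Lambda,J}$ itself. Choose $N$ with $L^N\le\delta\Lambda<L^{N+1}$, and measure momenta and energies in units of $L^N$. The form factor becomes $1_{(0,1)}+f$, with $f$ supported in $[1,\infty)$ and $\|f\|\le C$. Use $p>1$ as the shell. The result is an element $W_N$ with coordinates $(g_N,K_N)$, together with $\varepsilon_N$ and $X_N$ of order $J^2$. The same computation gives
$$g_N=J+J^2\log(c_\chi\Lambda/L^N)+O(J^3),\qquad\|K_N\|\le CJ^2.\tag{13}$$

**Step 5. Convergence of the couplings.** Take $(\Lambda,J)=(\Lambda_n,J_n)$. Iterating the map gives $W_j$, $\varepsilon_j$ and $X_j$ for $j=N-1,N-2,\dots$, as long as $g_j$ stays small. By (12) and (13), along the orbit,
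$$\|K_j\|\le Cg_j^2,\qquad g_{j-1}-g_j\ge bg_j^2/2,\qquad\sum_{i\ge j}g_i^2\le Cg_j.$$

Put $K_{**}=(1-A)^{-1}K_*$ and $\Delta_j=K_j-g_j^2K_{**}$. Then $\Delta_{j-1}=A\Delta_j+O(g_j^3)$, so $\|\Delta_j\|\le Cg_j^3+C2^{j-N}J^2$. With $\tilde c=c+\lambda_1(K_{**})$,
$$g_{j-1}=g_j+bg_j^2+\tilde c\,g_j^3+O(g_j^4+g_j\|\Delta_j\|).$$
Define
$$\beta=(b^2-\tilde c)/b,\qquad\Phi(g)=-1/g+\beta\log g.$$
Then $\Phi(g_{j-1})-\Phi(g_j)=b+O(g_j^2+2^{j-N}J)$. Summing and using (13), we get
$$\Phi(g_j)=\log T_n-bj+O(g_j).\tag{14}$$
By induction, the orbit therefore exists down to some $j_0$ that is independent of $n$. Enlarging $j_0$ if necessary, we have $0.9\le bj\,g_j\le1.1$ for $j_0\le j\le N$.

Now compare the orbits for two indices $n,n'$. Let $d_j$ be the distance between their $g_j$, and $\kappa_j$ the distance between their $K_j$. Differentiating (12) gives
$$d_{j-1}\le\Big(1+\frac{2.2}j+\frac C{j^2}\Big)d_j+\frac Cj\kappa_j,\qquad\kappa_{j-1}\le\frac23\kappa_j+\frac Cjd_j.$$
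If $j_0$ is large, the quantity $\rho_j=d_j+4C\kappa_j/j$ satisfies $\rho_{j-1}\le(1+2.5/j)\rho_j$.

On the other hand, (14) and $\kappa_i\le Ci^{-2}$ give $\rho_i\le C(i^{-3}+|\log(T_n/T_{n'})|)$. So for all fixed $i>j$,
$$\limsup_{n,n'\to\infty}\rho_j\le Ci^{2.5}\,i^{-3}.$$
Letting $i\to\infty$, we conclude that $W_j$, and hence $\varepsilon_j$, converge as $n\to\infty$ for every $j\ge j_0$.

**Step 6. Convergence of the resolvents.** Let $P_j$ project onto the states with no particle of energy above $L^j$. Fix $z_{j_0}\ge1$ and put
$$Lz_{j+1}=z_j+\varepsilon_j,\qquad\zeta=L^N(z_N+\varepsilon_N).$$
Since $\varepsilon_j=O(j^{-2})$, we have $z_j=L^{j_0-j}z_{j_0}+O(j^{-2})$. In particular $z_j\ge-\frac18$.

For $j\le N$, let $\mathsf H_j$ be $L^j\mathsf H_{W_j}(z_j)$, transported to $P_j\mathscr H$ by dilation. Put $\mathsf H_{N+1}=H_n+\zeta$. By (10), the Schur complement of $\mathsf H_{j+1}$ with respect to $P_j$ is $(1-X_j)\mathsf H_j$. The operator $\mathsf H_{j_0}$ is invertible by a Neumann series, and $\|\mathsf H_{j_0}^{-1}\|\le2L^{-j_0}$. So (4) gives, successively for $j=j_0,\dots,N$,
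$$\mathsf H_{j+1}^{-1}=\bar{\mathsf H}_{j+1}^{-1}+U_j\mathsf H_j^{-1}U_j^\#,\qquad\|\bar{\mathsf H}_{j+1}^{-1}\|\le CL^{-j}.$$

Here $U_j=P_j+O(1/j)$, and the range of the error is orthogonal to $P_j\mathscr H$. Likewise $U_j^\#=(1-X_j)^{-1}(P_j+O(1/j))$, and the error vanishes on $P_j\mathscr H$. By this orthogonality, both norms are at most $1+C/j^2$.

The products $\mathcal U_j=U_N\cdots U_j$ and $\mathcal U_j^\#=U_j^\#\cdots U_N^\#$ therefore have norm at most $1+C/j$. We also have $P_j\,\mathcal U_j=P_j$ and, by telescoping, $\mathcal U_j^\#P_j=P_j+O(1/j)$. By Pythagoras' theorem, $\mathcal U_j$ and $\mathcal U_j^\#$ lie within $Cj^{-1/2}$ of $P_j$.

With $\mathcal U_{N+1}=\mathcal U_{N+1}^\#=1$, iteration gives
$$(H_n+\zeta)^{-1}=\mathcal U_j\mathsf H_j^{-1}\mathcal U_j^\#+\sum_{i=j+1}^{N+1}\mathcal U_i\bar{\mathsf H}_i^{-1}\mathcal U_i^\#.$$
This formula, and its analogue for $\mathsf H_j^{-1}$, show that all the inverses are bounded by $CL^{-j_0}$. It also gives
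$$\|(H_n+\zeta)^{-1}-\mathsf H_j^{-1}P_j\|\le Cj^{-1/2},\qquad P_j(H_n+\zeta)^{-1}=\mathsf H_j^{-1}\mathcal U_j^\#.\tag{15}$$

Let $\zeta_n$ be the value of $\zeta$ for $z_{j_0}=1$. Every $z_{j_0}\ge1$ was allowed, so $H_n+\zeta$ is invertible for all $\zeta\ge\zeta_n$. Thus $H_n+\zeta_n>0$.

By Step 5, for fixed $j$ the bounded operators $\mathsf H_j-H_0$ converge in norm as $n\to\infty$. By (15), $(H_n+\zeta_n)^{-1}$ is then a Cauchy sequence. Call its limit $R_\infty\ge0$.

**Step 7. The limit is a resolvent.** Repeat Step 6 with a large $j$ in place of $j_0$, and with $z_j=1$. This produces numbers $\zeta_n^{(j)}\ge\zeta_n$. The operators $R_{n,j}=L^j(H_n+\zeta_n^{(j)})^{-1}$ satisfy
$$\|R_{n,j}\|\le C,\qquad\|P_jR_{n,j}P_j-(1+L^{-j}H_0)^{-1}P_j\|\le C/j,$$
with $C$ independent of $j$.

Suppose that $R_\infty u=0$. Then $R_{n,j}u\to0$ as $n\to\infty$, and so
$$\|(1+L^{-j}H_0)^{-1}P_ju\|\le C\|u\|/j+C\|(1-P_j)u\|.$$
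Letting $j\to\infty$ gives $u=0$. Hence $R_\infty^{-1}$ is a densely defined self-adjoint operator. Finally, $E_n+\zeta_n\to\|R_\infty\|^{-1}$. The theorem holds with $H_T^{\rm ren}=R_\infty^{-1}-\|R_\infty\|^{-1}$. ∎

The next proposition shows that the interaction survives in the limit: unlike $H_0$, the limit has no fully polarized states of low energy.

**Proposition 3.2.** *In the setting of Theorem 3.1, let $\Psi_n$ be unit vectors with $\|(H_n-E_n)\Psi_n\|\to0$. Then $(S^3-s)\Psi_n$ does not tend to $0$.*

*Proof.* Suppose that it does. Fix a large $j$ and let $u=P_j\Psi_n$. The vectors $(H_n+\zeta_n)\Psi_n$ are bounded. So (15) gives $\|\Psi_n-u\|\le Cj^{-1/2}$ and $\|\mathsf H_ju\|\le C$.

Dilate to $\mathscr H_1\otimes\mathscr F$, and write $h_0=d\Gamma(p)$ and $W_j=J^{(j)}V+K_j$. Then
$$\|(h_0+J^{(j)}V)u\|\le Cj^{-2},\qquad C^{-1}\le jJ^{(j)}\le C.$$
In particular $\|h_0u\|\le C/j$.

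Let $\pi$ project onto $S^3=s-1$, and put $v=\pi Vu$. Since $[h_0,V]$ is bounded, $\|h_0v\|\le C$. Taking the scalar product of $(h_0+J^{(j)}V)u$ with $v$, we find
$$J^{(j)}\|v\|^2\le Cj^{-2}+C\|\pi u\|.$$
By hypothesis $\pi u\to0$. Hence $\limsup_n\|v\|^2\le C/j$.

The hypothesis also gives $v-\frac12S^-\psi^*\sigma^+\psi\,u\to0$. Here $S^-=S^1-iS^2$, $\sigma^+=(\sigma^1+i\sigma^2)/2$ and $\psi=\psi(1_{(-1,1)})$. By (2), $\liminf_n\|v\|^2$ tends to $sk/2>0$ as $j\to\infty$. This is a contradiction. ∎

## 4. Direct proof of screening

**Theorem 4.1.** *Assume A$_0$.*

1. *Assume A$_I'$. There are $J_0,C>0$ such that, for all $0<J<J_0$ and all $\Lambda>0$,*
$$\mathcal M(H_{\Lambda,J})=0\quad\text{if }s=\tfrac12,\qquad\mathcal M(H_{\Lambda,J})\le s-\tfrac12+CJ\quad\text{for every }s.$$
2. *For every $T>0$, $\ \mathcal M(H_T^{\rm ren})\in\{0,\frac12,1,\dots,s-\frac12\}$. In particular, it vanishes if $s=\frac12$.*

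The proof of part 1 does not use Section 3.

*Proof.* We treat both parts at once, through a sequence $H_n$ of operators with cut off. In part 1 it is the constant sequence $H_{1,J}$, which suffices by dilation. In part 2 it is a sequence as in Theorem 3.1, with $\chi\in C_c^\infty$. We write $\tilde H=H_n-\inf\operatorname{spec}H_n$, and we often omit the index $n$.

**Step 1. Separating the irregular part of the band.** In part 1, choose $\eta\in C_c^\infty$ with $0\le\eta\le1$ and $\eta=1$ on some $[-\delta,\delta]$, supported where $\chi$ is in $H^1$. Put
$$\chi_1=\eta\chi\in H^1(\mathbb R),\qquad\chi_2=(1-\eta^2)^{1/2}\chi.$$
Add a second, uncoupled copy of the modes with $|p|>\delta$. This does not change (3). A $p$-dependent rotation of the two copies preserves $H_0$ and turns the field in (1) into
$$\psi=\psi^{(1)}(\chi_1)+\psi^{(2)}(\chi_2).$$
Let $\Sigma^\mu$ be the total spin of the second copy. It commutes with $H_0$, and $|\Sigma^\mu|\le H_0/2\delta$.

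In part 2 there is no second copy. There we set $\chi_1=\chi_{\Lambda_n}$ and $\Sigma^\mu=0$.

**Step 2. Currents.** For real $f\in C_c^\infty(0,\infty)$, let $I^\mu(f)$ be the normal ordered second quantization, on the first copy, of the operator
$$\varphi\longmapsto\tfrac12\sigma^\mu\int f(q)\,\varphi(\cdot+q)\,dq.$$
It transfers momentum $q$ out of the electron gas.

We use the standard commutation rules [20]. Suppose that the blocks $\mathsf a_{-+},\mathsf a_{+-}$ of a bounded operator $\mathsf a$, taken with respect to the sign of $p$, are Hilbert–Schmidt, and likewise for $\mathsf b$. Then the normal ordered second quantizations satisfy, on finite particle vectors,
$$[\hat{\mathsf a},\psi^*(\varphi)]=\psi^*(\mathsf a\varphi),\qquad[\hat{\mathsf a},\hat{\mathsf b}]=\widehat{[\mathsf a,\mathsf b]}+\operatorname{Tr}(\mathsf a_{-+}\mathsf b_{+-}-\mathsf b_{-+}\mathsf a_{+-}).$$
In our case these give
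$$\begin{gathered}[H_0,I^\mu(f)]=-I^\mu(qf),\qquad[I^1(f),I^2(f)]=iI^3(f*f)\ \text{ and cyclically},\\ [I^\mu(f),I^\mu(f)^*]=\frac k2\int qf(q)^2dq.\end{gathered}\tag{16}$$

Both $I^\mu(f)$ and its adjoint are $H_0$-bounded. For fixed support of $f$, the bound is a constant times $\|f\|_{H^1}$. Indeed, the compression of the one-particle operator to a bounded interval of momenta is trace class. The remainder is controlled by the number of particles with momenta away from $0$. Hence all the identities hold as forms on $D(H_0)$.

Define
$$Q^\mu(f)=I^\mu(f)+\Big(\int f\Big)(S^\mu+\Sigma^\mu).$$
Let $\chi_1^q=(\chi_1(\cdot+q)-\chi_1)/q$, and let $\chi_1^0$ be the derivative of $\chi_1$. The interaction is invariant under joint rotations, so in $[Q^\mu(f),V_\Lambda]$ only the shift of the form factor remains:
$$[Q^\mu(f),V_\Lambda]=\int qf(q)D^\mu(q)\,dq,$$
$$D^\mu(q)=\frac14\sum_\nu S^\nu\Big(\psi^{(1)*}(\chi_1^q)\,\sigma^\mu\sigma^\nu\psi+\psi^*\sigma^\nu\sigma^\mu\,\psi^{(1)}(\chi_1^{-q})\Big).$$

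The operators $D^\mu(q)$ are norm continuous in $q$, and $D^\mu(0)$ is self-adjoint. They are bounded uniformly in $q$ and $n$, because $\|\chi_\Lambda'\|\,\|\chi_\Lambda\|$ does not depend on $\Lambda$. Since $\int_{-\infty}^0\chi_1'\chi_1=\frac12$,
$$\langle D^\mu(0)\rangle_\Omega=\frac k2S^\mu.\tag{17}$$
With $F^\mu(q)=S^\mu+\Sigma^\mu-JD^\mu(q)$ we obtain
$$[\tilde H,Q^\mu(f)]=-I^\mu(qf)-J\int qfD^\mu\,dq=-Q^\mu(qf)+\int qfF^\mu\,dq.\tag{18}$$

Let $q_0=\inf\operatorname{supp}f\le1$, and let $\Psi$ have $\tilde H$-spectrum in $[0,q_0/2]$. Differentiate $e^{-t\tilde H}Q^\mu(e^{-tq}f)e^{t\tilde H}\Psi$ weakly in $t$. This vector tends to $0$ as $t\to\infty$. So (18) gives the pull-through formula
$$Q^\mu(f)\Psi=\int_0^\infty dt\int dq\ qf(q)\,e^{-t(\tilde H+q)}F^\mu(q)\,e^{t\tilde H}\Psi.\tag{19}$$
The operators $F^\mu(q)(\tilde H+1)^{-1}$ are bounded uniformly in $q$ and $n$. Hence (19) and the last identity in (16) give
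$$\|I^\mu(f)\Psi\|+\|I^\mu(f)^*\Psi\|\le C\big(\|f\|_1+\|q^{1/2}f\|_2\big)\|\Psi\|.\tag{20}$$
The same bound holds for $Q^\mu(f)$.

**Step 3. Vectors of zero energy.** There may be no ground state in Fock space, so we work with sequences. Fix a free ultrafilter on $\mathbb N$. Let $\mathscr K$ be the Hilbert space of bounded sequences in $\mathscr H$, with scalar product $\lim\langle\Psi_n,\Phi_n\rangle$ along the ultrafilter, modulo null sequences.

The operators $(\tilde H+1)^{-1}$ define a self-adjoint operator $0\le R\le1$ on $\mathscr K$. Let $\mathsf P$ project onto $\mathscr K_0=\ker(1-R)$. By Chebyshev's inequality, each $\Psi\in\mathscr K_0$ has a representative $(\Psi_n)$ with $\tilde H$-spectrum in $[0,\epsilon_n]$, where $\epsilon_n\to0$. We always use such representatives.

Put $\mathsf S^\mu=\mathsf PS^\mu\mathsf P$. We claim that the residual moment in question is
$$\mathcal M=\sup\operatorname{spec}\mathsf S^3.\tag{21}$$
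In part 2, $R$ is also defined by the constant sequence $(H_T^{\rm ren}+1)^{-1}$, by norm convergence. So in both parts it suffices to argue with one fixed operator $H$. Using vectors of $\mathscr K_0$ as trial states in (3) gives $\ge$. Conversely, let $B_n\downarrow0$, and minimize $H-B_nS^3$ up to an error $B_n^2$. The minimizing vectors have excess energy $O(B_n)$, so they define an element of $\mathscr K_0$. This gives $\le$.

**Step 4. The charge of the impurity and its cloud.** On $\mathscr K_0$ define the bounded self-adjoint operators
$$\mathsf Q^\mu=\mathsf P\big(S^\mu+\Sigma^\mu-JD^\mu(0)\big)\mathsf P\ \ \text{ in part 1},\qquad\mathsf Q^\mu=\mathsf S^\mu\ \ \text{ in part 2}.$$
Let $\Psi\in\mathscr K_0$. In the limit $n\to\infty$, the factor $e^{t\tilde H}$ in (19) may be replaced by 1. In part 2, moreover, $J_nD^\mu\to0$ in norm, so $F^\mu$ may be replaced by $S^\mu$. Thus, in $\mathscr K$,
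$$Q^\mu(f)\Psi=\int f(q)\,\frac{qR}{1-R+qR}\,F^\mu(q)\Psi\,dq.$$
As $q\downarrow0$, the fraction converges strongly to $\mathsf P$. Fix $f$ with $\int f=1$, and put $f_\epsilon=\epsilon^{-1}f(\cdot/\epsilon)$. We claim that, as $\epsilon\downarrow0$,
$$Q^\mu(f_\epsilon)\Psi\to\mathsf Q^\mu\Psi\ \text{ in norm},\qquad Q^\mu(f_\epsilon)^*\Psi\to\mathsf Q^\mu\Psi\ \text{ weakly}.\tag{22}$$

The first limit has just been shown. For the second, the vectors are bounded by (20), since both norms of $f_\epsilon$ there are independent of $\epsilon$. Their scalar products with $\mathscr K_0$ converge correctly, by the first limit. It remains to test them on $\operatorname{ran}(1-R)$, which is dense in $\mathscr K_0^\perp$.

Write $Q=Q^\mu(f_\epsilon)$ and $\Phi_n'=(\tilde H+1)^{-1}\Phi_n$. Then
$$\langle Q^*\Psi_n,\tilde H\Phi_n'\rangle=\langle Q^*\tilde H\Psi_n,\Phi_n'\rangle-\langle[\tilde H,Q]^*\Psi_n,\Phi_n'\rangle.$$
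The first term vanishes as $n\to\infty$, by (20). The second is $O(\epsilon)$, by (18) and by (20) applied to $qf_\epsilon$. This proves (22).

**Step 5. Quantization.** For $\Psi,\Psi'\in\mathscr K_0$, the relations (16) give
$$\langle Q^1(f_\epsilon)^*\Psi',Q^2(f_\epsilon)\Psi\rangle-\langle Q^2(f_\epsilon)^*\Psi',Q^1(f_\epsilon)\Psi\rangle=i\langle\Psi',Q^3((f*f)_\epsilon)\Psi\rangle.$$
Each scalar product on the left pairs a weakly convergent vector with a norm convergent one. So we may let $\epsilon\downarrow0$. The identity $[Q^1(f_\epsilon),S^2]=iS^3$ passes to the limit in the same way. Therefore
$$[\mathsf Q^1,\mathsf Q^2]=i\mathsf Q^3\ \text{ and cyclically},\qquad[\mathsf Q^1,\mathsf S^2]=i\mathsf S^3.\tag{23}$$
The bounded operators $\mathsf Q^\mu$ thus generate a unitary representation of $SU(2)$. They are unitarily equivalent to one another, and their spectrum is a finite symmetric subset of $\frac12\mathbb Z$.

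**Step 6. Conclusion.** *Part 1.* Let $\Psi\in\mathscr K_0$ be a unit vector, and write $\langle\cdot\rangle$ for its expectations. All the error terms below refer to $J\to0$ and are uniform in $\Psi$.

The bottom of the spectrum is at most $0$, so
$$\langle H_0\rangle\le-J\langle V_\Lambda\rangle\le CJ.$$
By (2), $\langle V_\Lambda\rangle=o(1)$. The same inequality then gives $\langle H_0\rangle=o(J)$, and hence $\langle\Sigma^3\rangle=o(J)$. By (2) and (17),
$$\langle\mathsf Q^3\rangle=\Big(1-\frac{kJ}2\Big)\langle S^3\rangle+o(J).\tag{24}$$
So $\|\mathsf Q^3\|<s$ for all small $J>0$. By Step 5, $\|\mathsf Q^3\|\le s-\frac12$. Now (21) and (24) give $\mathcal M\le s-\frac12+CJ$.

If $s=\frac12$, all the $\mathsf Q^\mu$ vanish. The last identity in (23) then gives $\mathsf S^3=0$, and so $\mathcal M=0$.

*Part 2.* Here $\mathsf S^3=\mathsf Q^3$. So $\mathcal M$ is an eigenvalue of $\mathsf S^3$ and belongs to $\{0,\frac12,\dots,s\}$. If $\mathcal M=s$, a corresponding eigenvector satisfies $S^3\Psi=s\Psi$. A subsequence of its representative then contradicts Proposition 3.2. ∎

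## 5. Applications

### 5.1. An impurity in a metal

Consider free electrons with an arbitrary spin-independent one-particle Hamiltonian, with the Fermi level at $0$. Couple a spin 1/2, with exchange constant $J_{\rm ex}>0$, to the spin density in one orbital. Suppose that the spectral measure of that orbital is $\rho(p)\,dp$.

By the spectral theorem, and up to uncoupled modes, the Hamiltonian is (1) with
$$\Lambda=1,\qquad\chi=\big(\rho/\rho(0)\big)^{1/2},\qquad J=\rho(0)J_{\rm ex}.$$
Assumption A$_I'$ holds if $\rho$ is positive and Lipschitz near $0$. No symmetry of the band is needed, and no regularity away from the Fermi level.

Theorem 4.1 therefore gives complete screening for all small $J_{\rm ex}>0$. This covers the tight-binding model on $\mathbb Z^d$ for every $d$, whenever the Fermi level lies inside the band and is not a van Hove energy.

### 5.2. The universal magnetization curve

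Norm resolvent convergence is preserved by a fixed bounded perturbation. So Theorem 3.1 remains true if any self-adjoint operator on $\mathscr H_1$ is added. In particular, the magnetic field needs no renormalization. The evolved spins $e^{itH_n}S^\mu e^{-itH_n}$ also converge strongly.

The concave functions $B\mapsto\inf\operatorname{spec}(H_n-BS^3)-E_n$ converge, and hence so do their derivatives wherever the limit is differentiable. By dilation, the limiting magnetization is a non-decreasing function of $B/T$ alone, the same for every cut off. It tends to $s$ as $B/T\to\infty$. For $s=\frac12$ it tends to $0$ as $B/T\to0$, by Theorem 4.1. This is the crossover from a free spin to a screened one, and $T$ is the Kondo scale.

## 6. Conclusive remarks

The limit operator is self-adjoint on the Fock space one starts from, and no dressing transformation is needed. Perturbation theory is used only at energies well above $T$. The lower energies are reached by inverting a single operator in Step 6 of Section 3. This is why the strongly coupled regime is included.

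Several finer predictions are not proved here. We have not computed $\beta$; formal perturbation theory gives $k/2$. For $s>\frac12$ we show that the residual moment of $H_T^{\rm ren}$ is quantized and reduced, but not that it equals the expected value $\max(s-k/2,0)$ of [13]. Theorem 4.1 also gives no rate as $B\to0$. So it does not distinguish the finite susceptibility expected for $k=2s$ from the singular behaviour expected for $k>2s$.
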